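# Transcendental canonical lifts of ordinary Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the canonical lift of an ordinary Calabi–Yau variety over a finite field need not be defined over a number field, unlike that of an abelian variety or K3 surface. In an explicit pencil of quintic threefolds, it is transcendental for all but a bounded number of ordinary members. Similar examples exist in every characteristic $p\ge 11$ other than $13$.

## 1. Introduction

Let $k$ be a finite field of characteristic $p$, with Witt vectors $W$ and $K_0=W[1/p]$. The Serre–Tate canonical lift of an ordinary abelian variety over $k$ is built one power of $p$ at a time, yet its generic fibre descends to a number field. The reason is that the Frobenius endomorphism lifts, so that the generic fibre has complex multiplication (CM). Canonical lifts of ordinary K3 surfaces are likewise of CM type [Ny], [Yu], and so they too descend.

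Building on [AZ], Brantner and Taelman have constructed canonical lifts of ordinary Calabi–Yau varieties of any dimension [BT, Theorem B]. They did not expect these to be of CM type in general [BT, Remark 8.34], and Moore has since given examples which are not [Mo, Theorem B]. His examples are reductions of a rigid threefold over $\mathbf Q$, so their canonical lifts are still defined over $\mathbf Q$. This leaves open whether canonical lifts over finite fields always descend to number fields. We show that they do not.

**Definition 1.1.** A projective lift over $W$ is *algebraic* if its geometric generic fibre has a model over $\overline{\mathbf Q}$, and *transcendental* otherwise.

### 1.1. Statement of results

Our first result concerns threefolds, the lowest dimension in which transcendence can occur.

**Theorem A.** *Consider the pencil of quintic threefolds*
$$X_t:\quad x_0^4x_1+t\,x_0^2x_1^3+x_1^5+x_0x_2^4+x_3^5+x_4^5=0,\qquad t\ne\pm2 .$$
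*There is a finite Galois-stable set $\Sigma\subset\overline{\mathbf Q}$ such that the following hold for every prime $p\equiv1 \pmod{80}$.*

1. *$X_{\bar t}$ is ordinary for all but finitely many $\bar t\in\overline{\mathbf F}_p$.*
2. *If $\bar t\in k$ and $X_{\bar t}$ is ordinary, then its canonical lift is $X_t$ for some $t\in W$ lifting $\bar t$. This lift is algebraic if and only if $t\in\Sigma$.*

*In particular, all but at most $|\Sigma|$ of the ordinary members over $\overline{\mathbf F}_p$ have transcendental canonical lift.*

By letting the dimension vary, we reach almost every characteristic.

**Theorem B.** *Let $n$ be even, with $n=10$ or $n\ge14$. The conclusions of Theorem A hold for the pencil*
$$X_t:\quad x_0^n+t\,x_0^{n/2}x_1^{n/2}+x_1^n+x_2^n+\dots+x_{n-1}^n=0,\qquad t\neq\pm2,$$
*for all primes $p\equiv1\pmod n$, with $\Sigma$ depending only on $n$. Taking $n=p-1$, transcendental canonical lifts exist for every prime $p\ge11$ with $p\ne13$.*

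The set $\Sigma$ consists of the $t$ for which an auxiliary abelian variety $A_t$ has CM. In §2 we use Moore's crystalline criterion for canonical lifts to show that a holomorphic $1$-form on $A_t$ is an eigenvector of Frobenius. In §3 we prove by Baker's method that, over a number field, such an eigenform forces Frobenius to lift to a quotient. In §4 we deduce that $A_t$ has CM, and that $\Sigma$ is finite by the André–Oort theorem.

**Remark 1.2.**

1. The pattern of a transcendence theorem followed by a finiteness statement for special points goes back to Wolfart [Wo]. Lam and Tripathy [LT] used it to show, assuming the Zilber–Pink conjecture, that complex attractor points need not be algebraic.
2. Proposition 3.1 is a crystalline counterpart of Wüstholz's analytic subgroup theorem [Wü], and its proof is in the spirit of [Bo]. For abelian varieties with real multiplication, Corollary 3.5 is a form of the local indecomposability theorems of Hida [Hi] and Zhao [Zh], which were proved by other means.
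3. We use that the members of our pencils are dominated by the product of a curve and a Fermat variety. We prove nothing about a general quintic, and we do not determine $\Sigma$.

### 1.2. Terminology and conventions

We normalise the $p$-adic valuation by $v(p)=1$ and fix an embedding $\overline{\mathbf Q}\subset\overline{K}_0$. For $X$ smooth and proper over $W$, we identify $H^i_{\rm dR}(X_{K_0})$ with the rational crystalline cohomology of the special fibre. It carries the Frobenius $\varphi$ and the linear operator $\pi=\varphi^{[k:\mathbf F_p]}$. A smooth hypersurface over $k$ is *ordinary* if its Newton and Hodge polygons coincide.

## 2. On canonical lifts in the two pencils

**Notation 2.1.** We call the pencils of Theorems A and B cases (A) and (B). We write $F_t$ for the defining form, $n$ for its degree and $d=n-2$. Put $m=80$ in case (A) and $m=n$ in case (B). In §§2 and 4 we assume $p\equiv1\pmod m$. The hypersurface $X_t$ is smooth whenever $m(t^2-4)$ is invertible.

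### 2.1. Recollections

Ordinary Calabi–Yau hypersurfaces satisfy the hypotheses of [BT, Theorem B] and [Mo, Theorem A], since their crystalline cohomology is torsionfree. Over $W$ with $p>2$, the quasicanonical lifts considered in [Mo] are canonical [Mo, §2.2]. We therefore have the following criterion.

**Theorem 2.2** (Moore). *Let $p>2$, and let $Y/k$ be an ordinary Calabi–Yau hypersurface of dimension $d\geq 3$. A formal lift of $Y$ to $W$ is the canonical lift if and only if the slope $1$ part of $H^d_{\rm cris}(Y/W)[1/p]$ is contained in $\mathrm{Fil}^1$.*

We also use three standard facts.

* The filtered $\varphi$-module $H^i_{\rm dR}(X_{K_0})$ is weakly admissible, as are its direct summands. Their Newton polygons thus lie above their Hodge polygons, with the same endpoints. If the two polygons coincide for a direct sum, they coincide for each summand.
* Degree-preserving algebraic correspondences between generic fibres commute with $\varphi$ [GM].
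* If $R$ is the Jacobian ring of $F_t$, then $P\mapsto\mathrm{Res}(P\Omega/F_t^{j+1})$ identifies $R_{jn}$ with $\mathrm{gr}^{d-j}H^d_{\rm prim}(X_t)$ in characteristic $0$ [Gr]. We put $\omega_X=\mathrm{Res}(\Omega/F_t)$.

### 2.2. Symmetries

Let $G$ be the group of the following matrices:

* in case (A), $\mathrm{diag}(\zeta^4,1,\zeta,\xi_3,\xi_4)$ with $\zeta\in\mu_8$ and $\xi_i\in\mu_5$;
* in case (B), $\mathrm{diag}(\zeta,1,\xi_2,\dots,\xi_{n-1})$ with $\zeta\in\mu_{n/2}$ and $\xi_i\in\mu_n$.

The coordinates $x_i$ have distinct characters, with values in $\mathbf Z_p^\times$. The $G$-invariant monomials of degree $n$ are exactly the $n+1$ monomials appearing in $F_t$.

**Lemma 2.3.**

1. *In characteristic $0$, the variety $X_t$ has a model over $\overline{\mathbf Q}$ only if $t$ is algebraic.*
2. *$X_{\bar t}$ is ordinary for all but finitely many $\bar t\in\overline{\mathbf F}_p$.*

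*Proof.* (1) In degree $n$, the $G$-invariant part of the Jacobian ideal of $F_0$ is spanned by the $x_i\,\partial F_0/\partial x_i$. These involve only monomials of $F_0$, so the ideal does not contain $\partial F_t/\partial t$. The Kodaira–Spencer class at $t=0$ is therefore nonzero, and the pencil is not isotrivial.

Suppose that $X_t$ had a model over $\overline{\mathbf Q}$ for a transcendental $t\in\mathbf C$. Applying automorphisms of $\mathbf C/\overline{\mathbf Q}$, all members with transcendental parameter would be isomorphic, a contradiction.

(2) Ordinarity is an open condition [Ka, Theorem 2.3.1], so it suffices to treat $\bar t=0$. Let $G_0$ be the group of diagonal matrices fixing $F_0$; it has exponent $m$. We claim that each character of $G_0$ occurs at most once in the Jacobian ring of $F_0$.

This is clear in case (B). In case (A), we have $G_0=\mu_{80}\times\mu_5^2$, where $\zeta\in\mu_{80}$ acts on $(x_0,x_1,x_2)$ by $(\zeta^{-4},\zeta^{16},\zeta)$. The Jacobian ring has the relations
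$$x_0x_2^3=0,\qquad x_2^4=-4x_0^3x_1,\qquad x_0^4=-5x_1^4,\qquad x_3^4=x_4^4=0,$$
which imply $x_1^5=0$. It is thus spanned by the monomials $x_2^ax_0^bx_1^cx_3^ix_4^j$ with $a,b,i,j\le3$ and $c\le4$. The residues $a-4b+16c$ modulo $80$ are distinct, which proves the claim.

As $p\equiv1\pmod m$, it follows that $H^d_{\rm prim}(X_0)$ is a direct sum of filtered $\varphi$-modules of rank one. For each of these the two polygons coincide. ∎

**Lemma 2.4.** *If $Y=X_{\bar t}$ is ordinary, then its canonical lift $\mathfrak X$ is $X_t$ for some $t\in W$ lifting $\bar t$.*

*Proof.* The criterion of Theorem 2.2 is unaffected if we change the identification $\mathfrak X_k\cong Y$ by an element of $G$. Hence each element of $G$ lifts to an automorphism of $\mathfrak X$. The lift is unique because $H^0(Y,T_Y)=0$, so $G$ acts on $\mathfrak X$.

The groups $H^1(Y,\mathcal O)$, $H^2(Y,\mathcal O)$ and $H^1(Y,\mathcal O(1))$ vanish. Therefore $\mathcal O(1)$ lifts uniquely, and its sections embed $\mathfrak X$ as a hypersurface of degree $n$ in $\mathbf P^{n-1}_W$. Since $p\nmid|G|$, the linearisation of $\mathcal O(1)$ lifts, and the $x_i$ lift to eigenvectors. The equation of $\mathfrak X$ is then $G$-invariant, so it involves only the monomials of $F_t$.

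The exponent matrix of $F_0$ has determinant prime to $p$. Rescaling the $x_i$ by elements of $1+pW$, we can thus make the coefficients of the monomials of $F_0$ equal to $1$. ∎

**Lemma 2.5.** *If $X_t/W$ is the canonical lift of an ordinary member, then the line $K_0\,\omega_X$ is $\varphi$-stable of slope $d$.*

*Proof.* Put $H=H^d_{\rm dR}(X_{t,K_0})$, and let $\chi\neq1$ be the character of $G$ on $\omega_X$. The eigenspaces of $G$ are direct summands of the filtered $\varphi$-module $H$, and $\mathrm{gr}^{d-j}H_\chi=(R_{jn})^G$.

Invariant elements of $R$ involve only $x_0,x_1,x_2$ in case (A), and only $x_0,x_1$ in case (B). They lie in the Jacobian ring of a nonsingular ternary quintic, respectively of a nonsingular binary form of degree $n$. These rings vanish in degrees above $9$ and $2n-4$ respectively. Hence $(R_{jn})^G=0$ for $j\ge2$.

By Poincaré duality, the Hodge weights of $H_{\chi^{-1}}$ are $0$, with multiplicity one, and $1$. By ordinarity, the same is true of its slopes. Its slope $1$ part and its $\mathrm{Fil}^1$ are therefore both hyperplanes, and they are equal by Theorem 2.2. The annihilator of this hyperplane in $H_\chi$ is both the slope $d$ part and $\mathrm{Fil}^d=K_0\,\omega_X$. ∎

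### 2.3. Passage to curves

Define integers by
$$(N;e_0,e_1,e_\infty)=\begin{cases}(40;\,25,\,14,\,27)&\text{in case (A)},\\ (N;\,N-1,\,1,\,N-1)\ \text{ with } N=n/2&\text{in case (B)}.\end{cases}$$
In both cases $e_0+2e_1+e_\infty=2N$. Let $C_t$ be the smooth projective model of
$$y^N=s^{e_0}(s^2+ts+1)^{e_1},$$
and let $\omega=ds/y$, which is a holomorphic form on $C_t$. For $t\in W$ with $t^2-4$ a unit, $C_t$ is a tame cover with four branch points that stay distinct modulo $p$. It therefore has good reduction.

**Proposition 2.6.** *If $X_t/W$ is the canonical lift of an ordinary member, then $\omega\in H^1_{\rm dR}(C_t)$ is an eigenvector of $\pi$ of slope $1$.*

*Proof.* We use a variant of the construction of Shioda and Katsura [SK]. Put $(\epsilon,h,M)=(1,2,20)$ in case (A) and $(0,N,n)$ in case (B). On the chart $x_1=1$, write $u=x_0$, $s=u^h$ and $f=s^2+ts+1$. Then $X_t$ is given by
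$$f+u^\epsilon x_2^{n-\epsilon}+x_3^n+\dots+x_{n-1}^n=0 .$$

Let $\widetilde C$ be the smooth projective curve given by $ua^4=b^5=f$ in case (A), and by $b^n=f$ and $a=b$ in case (B). Let $Z$ be the projective Fermat variety $1+z_2^M+\dots+z_{n-1}^M=0$, of dimension $d-1$. The formulas
$$x_2=a\,z_2^{M/(n-\epsilon)},\qquad x_i=b\,z_i^{M/n}\quad(i\ge3)$$
define a dominant rational map $\widetilde C\times Z\dashrightarrow X_t$.

Up to a constant, $\omega_X=du\wedge dx_2\wedge\dots\wedge dx_{n-2}/x_{n-1}^{n-1}$. Its pullback is $ab^{-3}du\wedge\omega_Z$ for a nonzero $(d-1)$-form $\omega_Z$ on $Z$. The pullback is holomorphic, so $\omega_Z$ is too. On the other hand, $y=u^{h-1}b^3/a$ defines a finite map $\widetilde C\to C_t$, along which $\omega$ pulls back to $h\,ab^{-3}du$.

Pulling back to $\widetilde C\times Z$ and pushing forward, we obtain a map
$$\psi\colon H^d_{\rm dR}(X_t)\to H^d_{\rm dR}(C_t\times Z)$$
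induced by a correspondence. It sends $\omega_X$ to a nonzero multiple of $\omega\otimes\omega_Z$. By Lemma 2.5, this tensor is an eigenvector of $\pi$ of slope $d$, so both of its factors are eigenvectors. Their slopes are at most $1$ and $d-1$ respectively, and so $\omega$ has slope exactly $1$. ∎

## 3. Frobenius eigenforms on abelian varieties

In this section $p$ is any odd prime, $K\subset K_0$ is a number field and $O=K\cap W$. Enlarging $K$, we assume $O/p=k$. Good reduction means good reduction over $O$.

For an invariant $1$-form $\eta$ on an abelian variety $A/K$, let $A^\eta$ be the largest abelian subvariety of $A_{\overline K}$ on which $\eta$ vanishes. By uniqueness, it is defined over $K$. The form $\eta$ descends to $A/A^\eta$, where it vanishes on no nonzero abelian subvariety.

**Proposition 3.1.** *Let $A/K$ have good reduction, with model $\mathcal A/O$. Let $\Gamma\subset\mathcal A_k$ be an abelian subvariety, and let $\eta\in H^0(A,\Omega^1)$. If the class of $\eta$ maps to zero in $H^1_{\rm cris}(\Gamma/W)[1/p]$, then $\Gamma$ maps to zero in the reduction of $A/A^\eta$.*

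A surjection of abelian varieties is injective on rational $H^1_{\rm cris}$. We may therefore replace $A$ by $A/A^\eta$ and $\Gamma$ by its image. Thus we assume that $\eta$ vanishes on no nonzero abelian subvariety and that $r=\dim\Gamma\ge1$, and we seek a contradiction. Put $g=\dim A$, and scale $\eta$ so that it is integral with nonzero reduction $\bar\eta$.

### 3.1. A primitive on the tube

Let $\mathcal D$ be the $p$-adically completed divided power envelope of $\Gamma$ in $\mathcal A_W$. The complex $\mathcal D\otimes\Omega^\bullet$ computes $H^*_{\rm cris}(\Gamma/W)$ [BO, §7], which is torsionfree. The class of $\eta$ thus vanishes integrally, and
$$\eta=d\ell\qquad\text{for some }\ell\in H^0(\Gamma,\mathcal D).$$
We normalise $\ell$ to vanish on the zero section. Its image in $H^0(\Gamma,\mathcal O_\Gamma)=k$ is then zero, so $\bar\eta$ restricts to zero on $\Gamma$.

The conormal bundle of $\Gamma$ in $\mathcal A_k$ is $\Lambda\otimes\mathcal O_\Gamma$, where $\Lambda$ is the space of invariant forms vanishing on $\Gamma$. Put $c=g-r-1\geq0$, and choose a basis $\bar y_1,\dots,\bar y_c,\bar w$ of $\Lambda$ with $\bar w=\bar\eta$. Let $J\subset\mathcal O_{\mathcal A}$ be the ideal of $\Gamma$.

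By a *chart* we mean an affine open $U\subset\mathcal A$ meeting $\Gamma$, together with étale coordinates $x=(x_1,\dots,x_r)$, $y=(y_1,\dots,y_c)$ and $w$. We require that $J=(p,y,w)$ on $U$, and that $y,w$ induce the chosen basis of the conormal bundle. Charts cover $\Gamma$.

Let $S$ be the $p$-adic completion of $\mathcal O(U)/(y,w)$. Since $S/p=\mathcal O(\Gamma\cap U)$ is a domain, $v$ extends to a valuation on $S[1/p]$. The $J$-adic completion of $\mathcal O(U)$ is $S[[y,w]]$, and $\mathcal D(U)$ is the completed divided power algebra over $S$ in $y,w$.

For $\frac1{p-1}<\theta<1$, let $\mathcal O_\theta(U)$ be the ring of series
$$h=\sum h_{b,e}\,y^bw^e,\qquad h_{b,e}\in S[1/p],\qquad v(h_{b,e})+\theta(|b|+e)\to\infty .$$
Let $v_\theta(h)$ be the minimum of these numbers. Because $\theta<1$, this ring is the completion of $\mathcal O(U)[1/p]$ for the filtration by the modules $\sum_{j+\theta i\ge\gamma}p^jJ^i$, where $j\in\mathbf Z$ and $i\geq0$. In particular, $\mathcal O_\theta(U)$ and $v_\theta$ do not depend on the coordinates.

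If $\theta$ is irrational and $h\ne0$, then $v_\theta(h)=j+\theta i$ for unique integers $j$ and $i$. The class of $h$ in the associated graded ring is its *initial form*
$$\mathrm{in}(h)=\sum_{|b|+e=i}(p^{-j}h_{b,e}\bmod p)\,\bar y^b\bar w^e\ \in\ \mathcal O(\Gamma\cap U)\otimes\mathrm{Sym}^i\Lambda ,$$
which is again independent of the coordinates.

**Lemma 3.2.** *We have $\mathcal D(U)\subset\mathcal O_\theta(U)$ and $v_\theta(\ell-w)>\theta$. Every $h\in\mathcal O_\theta(U)$ is uniquely of the form*
$$h=h^\flat+\ell h',\qquad h^\flat=\sum_b h_b\,y^b,\quad h_b\in S[1/p],$$
*with $h^\flat,h'\in\mathcal O_\theta(U)$. Moreover $v_\theta(h)=\min\big(v_\theta(h^\flat),\,\theta+v_\theta(h')\big)$.*

*Proof.* A divided power monomial of degree $i\ge1$ has valuation at least $\theta i-\frac{i-1}{p-1}$. This tends to infinity with $i$, and it exceeds $\theta$ for $i\ge2$.

The term of $\ell$ of degree $0$ lies in $pS$, because $\ell|_\Gamma=0$. Its term of degree $1$ is congruent to $w$ modulo $p$, because $d\ell=\eta$ and $\bar w=\bar\eta$. This proves the first two assertions.

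The continuous substitution $w\mapsto\ell$ therefore differs from the identity by an operator which raises $v_\theta$ by a fixed positive amount. It is thus an isometric automorphism of $\mathcal O_\theta(U)$, and the remaining assertions follow. ∎

### 3.2. A Schwarz lemma

Fix a very ample line bundle $L$ on $\mathcal A/O$ and a basis $\xi_0,\dots,\xi_\rho$ of its sections, with $\xi_0$ nonzero at the origin of $\mathcal A_k$. Fix a chart $U_0$ containing the zero section, such that $\xi_0$ is invertible on $U_0$ and the coordinates vanish on the zero section. We trivialise $L$ on $U_0$ by $\xi_0$.

Taylor expansion at the origin embeds $S$ in $W[[x]]$. The Taylor series of $\ell$ is the formal integral of $\eta$, so it lies in $K[[x,y,w]]$. Hence $(x,y,\ell)$ are formal coordinates over $K$, and $\ell=0$ is the formal subgroup with Lie algebra $\ker\eta$.

For $\sigma\in H^0(\mathcal A,L^D)$, write the restriction of $\sigma$ to this formal subgroup as
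$$\sum_{a,b}c_{a,b}(\sigma)\,x^ay^b,\qquad c_{a,b}(\sigma)\in K .$$
By Lemma 3.2, this series is the Taylor expansion of $\sigma^\flat$.

Fix $\frac1{p-1}<\theta_0<\theta<1$ with $\theta$ irrational, and let $\kappa$ be the degree of $\Gamma$ with respect to $L$.

**Lemma 3.3.** *Suppose that $c_{a,b}(\sigma)=0$ whenever $|a|\le\kappa D$ and $|b|<T$. Then for all $a$ and $b$,*
$$v(c_{a,b}(\sigma))\ge(\theta-\theta_0)T-|b| .$$

*Proof.* Write $\sigma^\flat=\sum h_by^b$ on $U_0$. We may assume $\sigma^\flat\ne0$; let $v_\theta(\sigma^\flat)=j+\theta i$.

We first globalise the initial form. For a function $h$ on any chart, Lemma 3.2 shows that $v_\theta(h^\flat)$ is the maximum of $v_\theta$ on the coset $h+\ell\,\mathcal O_\theta(U)$. Any element of the coset attaining this maximum has initial form congruent to $\mathrm{in}(h^\flat)$ modulo $\bar w$. Thus $v_\theta(h^\flat)$ and $\mathrm{in}(h^\flat)\bmod\bar w$ are independent of the coordinates.

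They are also compatible with shrinking $U$, since $\Gamma$ is integral. Multiplying $h$ by a unit of $\mathcal O(U)$ preserves the valuation, and multiplies the initial form by the restriction of that unit to $\Gamma$. The initial forms of $\sigma^\flat$ on the various charts therefore glue to a nonzero element of
$$H^0(\Gamma,L^D)\otimes\mathrm{Sym}^i(\Lambda/k\bar w).$$

Consequently, for some $b$ with $|b|=i$, the function $p^{-j}h_b\bmod p$ extends to a nonzero section of $L^D$ on $\Gamma$. The divisor of this section has degree $\kappa D$, so its multiplicity at the origin is at most $\kappa D$. Hence $c_{a,b}(\sigma)\ne0$ for some $a$ with $|a|\le\kappa D$. The hypothesis now gives $i\ge T$.

Next we compare the two radii. We have $\mathcal O_{\theta_0}(U_0)\subset\mathcal O_\theta(U_0)$, so by uniqueness $\sigma^\flat$ is the same for $\theta_0$ and $\theta$. As $\sigma$ is integral,
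$$j+\theta_0i\ \ge\ v_{\theta_0}(\sigma^\flat)\ \ge\ v_{\theta_0}(\sigma)\ \ge\ 0 .$$
Therefore $v_\theta(\sigma^\flat)\ge(\theta-\theta_0)i\ge(\theta-\theta_0)T$. The lemma follows, since
$$v(c_{a,b}(\sigma))\ge v(h_b)\ge v_\theta(\sigma^\flat)-\theta|b|. \qquad ∎$$

### 3.3. The auxiliary section

Below, constants depend only on the data fixed so far.

**Lemma 3.4.** *There is an integer $\Delta\ge1$ with the following property. If $\sigma$ is a monomial of degree $D\geq2$ in the $\xi_i$ and $\nu=|a|+|b|$, then $\Delta^{D+\nu}a!\,b!\,c_{a,b}(\sigma)$ is an algebraic integer. Its conjugates are bounded by $\exp\big(O((D+\nu)\log(D+\nu))\big)$.*

*Proof.* Choose an affine neighbourhood $U'$ of the origin in $U_{0,K}$ on which $dx,dy,\eta$ form a basis of $\Omega^1$. The vector fields $\partial_1,\dots,\partial_{g-1}$ dual to $dx,dy$ and killing $\eta$ are regular on $U'$. They are the partial derivatives with respect to $x,y$ in the coordinates $(x,y,\ell)$. Thus $a!\,b!\,c_{a,b}(\sigma)$ is the value at the origin of an iterated derivative of $\sigma/\xi_0^D$ of order $\nu$.

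Choose generators $f_j$ of $\mathcal O(U')$ which include the $\xi_i/\xi_0$, and write each $\partial_if_j$ as a polynomial in these generators. By induction on $\nu$, the derivative in question is a polynomial in the $f_j$ of degree $D+O(\nu)$. Its coefficients have a common denominator $\Delta_0^\nu$, with $\Delta_0$ fixed. Under each complex embedding, the sum of their absolute values is at most $(C(D+\nu))^\nu$ for a constant $C$. Now evaluate at the origin. ∎

We use the following case of Philippon's zero estimate [Ph, Théorème 2.1].

> *Let $\mathfrak w\subset\mathrm{Lie}\,A_{\mathbf C}$ be a subspace. Suppose that a form of degree $D$ does not vanish identically on $A$, but vanishes at the origin to order greater than $gT'$ along $\exp\mathfrak w$. Then there is an abelian subvariety $A'\ne A_{\mathbf C}$ such that*
> $$\binom{T'+e}{e}D^{\dim A'}=O(D^g),\qquad e=\dim\mathfrak w/(\mathfrak w\cap\mathrm{Lie}\,A').$$

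*Proof of Proposition 3.1.* We have $r+c=g-1$ and $c<g-1$, so $r+c\cdot\frac g{g-1}<g$. We can therefore choose
$$\lambda>\lambda'>\frac g{g-1}\qquad\text{with}\qquad\delta:=g-r-c\lambda>0 .$$
Let $D$ be large, and put $T=\lceil D^\lambda\rceil$ and $T'=\lceil D^{\lambda'}\rceil$.

*Construction.* Choose $\gg D^g$ monomials of degree $D$ in the $\xi_i$ which are linearly independent on $A$. We seek a nonzero integral linear combination $\sigma$ of them satisfying the hypothesis of Lemma 3.3.

Expand the conditions in an integral basis of $K$. By Lemma 3.4, they amount to $O(D^rT^c)=O(D^{g-\delta})$ linear equations, with integer coefficients bounded by $\exp(O(T\log D))$. Siegel's lemma gives a solution $\sigma\ne0$ whose coefficients are bounded by
$$\exp\big(O(D^{-\delta}T\log D)\big)=\exp(o(T)).$$

*Extrapolation.* Let $\nu=|a|+|b|\le gT'$, and put $\gamma=\Delta^{D+\nu}a!\,b!\,c_{a,b}(\sigma)$. Since $T'\log D=o(T)$, Lemma 3.4 shows that $\gamma$ is an algebraic integer whose norm has absolute value at most $\exp(o(T))$.

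By Lemma 3.3, this norm has $p$-adic valuation at least $(\theta-\theta_0)T-gT'$. Hence $\gamma=0$ once $D$ is large. In other words, $\sigma$ vanishes at the origin to order greater than $gT'$ along $\exp(\ker\eta)$.

*Contradiction.* Apply the zero estimate with $\mathfrak w=\ker\eta$. If $A'=0$, then $e=g-1$ and $T'^{\,g-1}=O(D^g)$. If $A'\ne0$, then $\eta$ does not vanish on $A'$. In that case $e=g-\dim A'\ge1$, and $T'=O(D)$. Both estimates fail for large $D$, because $\lambda'>g/(g-1)$. ∎

**Corollary 3.5.** *Let $A/K$ have good reduction, and let $0\ne\omega\in H^0(A,\Omega^1)$ satisfy $\pi\omega=\alpha\omega$ with $\alpha\in K$. Put $B=A/A^\omega$. Then the Frobenius endomorphism of the reduction of $B$ lifts to $\mathrm{End}(B)\otimes\mathbf Q$.*

*Proof.* We also write $\pi$ for this endomorphism. The relation $\pi\omega=\alpha\omega$ holds on $B$. On $B\times B$, the class of the form
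$$\eta=\mathrm{pr}_2^*\omega-\alpha\,\mathrm{pr}_1^*\omega$$
therefore vanishes on the graph $\Gamma$ of $\pi$.

Let $(q_1,q_2)\colon B\times B\to B'$ be the quotient by $(B\times B)^\eta$. Since $\omega$ vanishes on no nonzero abelian subvariety of $B$, the map $q_2$ has finite kernel. By Proposition 3.1, we have $q_1+q_2\pi=0$ on special fibres. So $q_2$ is surjective on special fibres, and hence is an isogeny. Then $-q_2^{-1}q_1$ lifts $\pi$. ∎

## 4. Members of CM type

We return to the notation of §2 and put $E=\mathbf Q(\zeta_N)$. Let $A_t$ be the largest quotient of the Jacobian of $C_t$ on which the deck group $\mu_N$ acts through $\mathbf Z[\zeta_N]$. Its first cohomology is the sum of the eigenspaces $V_\tau\subset H^1(C_t)$, for $\tau\in(\mathbf Z/N)^\times$, on which $\mu_N$ acts as it does on $y^{-\tau}$.

Write $\mu_i(\tau)$ for the fractional part of $\tau e_i/N$. By the Chevalley–Weil formula (see [DM, §2]),
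$$\dim V_\tau=2,\qquad\dim V_\tau^{1,0}=\mu_0(\tau)+2\mu_1(\tau)+\mu_\infty(\tau)-1 .$$
Thus $H^1(A_t,\mathbf Q)$ has dimension $2$ over $E$, and $\omega$ spans $V_1^{1,0}$. We define
$$\Sigma=\{\,t\in\mathbf C\setminus\{\pm2\}:A_t\text{ has CM}\,\}.$$

### 4.1. Algebraic canonical lifts

**Proposition 4.1.** *If $X_t/W$ is the canonical lift of an ordinary member and $t$ is algebraic, then $A_t$ has CM.*

*Proof.* By Proposition 2.6, we have $\pi\omega=\alpha\omega$ with $\alpha\in K_0$ of slope $1$. As an eigenvalue of Frobenius, $\alpha$ is algebraic. Choose a number field $K\subset K_0$ containing $t$, $\alpha$ and $\zeta_N$.

The subvariety $A_t^\omega$ is stable under $\mu_N$, because $\omega$ is an eigenform for $\mu_N$. If it is nonzero, then both it and the quotient have $H^1$ of dimension one over $E$, and so $A_t$ has CM.

Otherwise, Corollary 3.5 lifts Frobenius to an element $\tilde\pi\in\mathrm{End}(A_t)\otimes\mathbf Q$. It commutes with $E$, as this may be checked on the special fibre.

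Suppose that $\tilde\pi\in E$. Then $\pi$ acts on $V_1$ by the scalar $\alpha$, so the slopes of $V_1$ sum to $2$. But $V_1$ is a weakly admissible filtered $\varphi$-module with Hodge weights $0$ and $1$, a contradiction.

Hence $\tilde\pi\notin E$. Since Frobenius is semisimple, $E[\tilde\pi]$ is a commutative semisimple algebra of dimension $2[E:\mathbf Q]=2\dim A_t$. Thus $A_t$ has CM. ∎

### 4.2. Finiteness

**Proposition 4.2.** *The set $\Sigma$ is finite, Galois-stable and contained in $\overline{\mathbf Q}$.*

*Proof.* The set is stable under $\mathrm{Aut}(\mathbf C)$, so it suffices to prove that it is finite.

Call $\tau$ *indefinite* if $\dim V_\tau^{1,0}=1$. For such $\tau$, the line $V_\tau^{1,0}$ is spanned by $s^{-\mu_0}(s^2+ts+1)^{-\mu_1}ds$, where $\mu_i=\mu_i(\tau)$. It defines a multivalued period map $z_\tau(t)$ to a disc $\mathbb D_\tau\subset\mathbf P(V_\tau)$. This map is nonconstant by [DM, Proposition 3.9], since the cross-ratio of the branch points varies with $t$.

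The periods of this form satisfy Gegenbauer's equation
$$(t^2-4)I''+(2\mu_1+1)\,t\,I'+(1-\mu_0)(1-\mu_\infty)\,I=0,$$
whose exponents at $t=2$ are $0$ and $\varepsilon_\tau=\tfrac12-\mu_1(\tau)$. As $z_\tau$ is a ratio of two independent solutions, its Schwarzian derivative at $t=2$ has leading term
$$\frac{1-\varepsilon_\tau^2}{2(t-2)^2}.$$

Suppose that $\Sigma$ is infinite. After an isogeny and a finite cover of the base, the $A_t$ define a curve in the moduli space of principally polarised abelian varieties. This curve has infinitely many CM points. By the André–Oort theorem [Ts], a subvariety with Zariski dense CM points is special.

The period map of the family therefore factors through a one-dimensional Hermitian symmetric domain $\mathbb D$. This domain is homogeneous under $\mathbf M(\mathbf R)^+$, where $\mathbf M$ is the generic Mumford–Tate group. Since $\mathbf M$ commutes with $E$, each indefinite $\tau$ gives a nonconstant equivariant holomorphic map $\mathbb D\to\mathbb D_\tau$.

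The image of this map is an open orbit of a group of isometries, so it is the whole disc. By homogeneity the map is a covering, and hence an isomorphism. Thus $z_\tau$ is a Möbius transform of $z_1$. Comparing Schwarzian derivatives gives
$$|\varepsilon_\tau|=|\varepsilon_1|\qquad\text{for every indefinite }\tau .$$

We show that this fails in both cases.

* In case (A), take $\tau=7$. Then $(\mu_0,\mu_1,\mu_\infty)=\tfrac1{40}(15,18,29)$, so $\tau$ is indefinite. But $\varepsilon_7=\tfrac1{20}$, whereas $\varepsilon_1=\tfrac3{20}$.
* In case (B), every $\tau$ is indefinite, and $\varepsilon_\tau=\tfrac12-\tfrac\tau N$ for $0<\tau<N$. Since $N=5$ or $N\ge7$, there is a unit $\tau\not\equiv\pm1\pmod N$. For this $\tau$ we have $|\varepsilon_\tau|\ne|\varepsilon_1|$. ∎

*Proof of Theorems A and B.* The set $\Sigma$ is independent of $p$, and it is finite by Proposition 4.2. Part (1) is Lemma 2.3(2).

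For part (2), the canonical lift is of the form $X_t$ by Lemma 2.4. If it is algebraic, then $t$ is algebraic by Lemma 2.3(1), and so $t\in\Sigma$ by Proposition 4.1. The converse holds because $\Sigma\subset\overline{\mathbf Q}$. Distinct $\bar t$ have distinct lifts $t$, which gives the bound $|\Sigma|$.

Finally, if $p\ge11$ and $p\ne13$, then $n=p-1$ is even, and either $n=10$ or $n\geq14$. ∎

**Remark 4.3.** The transcendental lifts above are not of CM type, so the expectation of [BT, Remark 8.34] holds already for quintic threefolds.

Indeed, embed $K_0$ in $\mathbf C$ and suppose that the Hodge structure $H^d(X_t,\mathbf Q)$ has CM. The cohomology of the Fermat variety $Z$ has CM as well. Contracting the image of $\psi$ with $H^{d-1}(Z,\mathbf Q)^\vee$ gives a CM Hodge substructure of $H^1(C_t,\mathbf Q)$ whose complexification contains $\omega$. Then $A_t/A_t^\omega$ has CM. If $A_t^\omega\neq0$, its $H^1$ has dimension one over $E$, so in either case $A_t$ has CM. Hence $t\in\Sigma$.
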